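\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{AssA}{Assumption A}
\newtheorem*{AssB}{Assumption B}
\numberwithin{equation}{section}

\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
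\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Exponential ergodicity of the two-dimensional\\ hyperbolic sine-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the renormalized damped sine-Gordon equation on the two-dimensional torus, driven by space-time white noise, converges to its Gibbs measure exponentially fast in a Wasserstein distance. The coupling constant is arbitrary, and the range $\beta^2<4(3-\sqrt6)\pi\approx2.2\pi$ extends past the first threshold $2\pi$. The proof splits the noise into a rough part, which is frozen, and a smooth part, which is used to build a generalized coupling.
\end{abstract}

\section{Introduction}

A damped wave equation shrinks the singularities of its initial condition but never removes them. Even under white noise forcing, its law at a finite time can therefore be singular with respect to the equilibrium. If the nonlinearity has to be renormalized, it also depends discontinuously on the state. Both features are present in the \emph{hyperbolic sine-Gordon model}
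\begin{equation}\label{SG}
\partial_t^2u+\partial_tu+(1-\Delta)u+\lambda:\!\sin(\beta u)\!:\;=\sqrt2\,\xi,\qquad x\in\T^2,
\end{equation}
where $\xi$ is space-time white noise. This equation is the canonical stochastic quantization of the massive sine-Gordon field, so its solutions are supposed to converge to the sine-Gordon Gibbs measure. To our knowledge, neither this convergence nor the ergodicity of that measure has been proved. Our main result (Theorem~\ref{T:SG}) establishes convergence at an exponential rate for every $\lambda\in\R$ and every $\beta^2<4(3-\sqrt6)\pi$.

\medskip
We briefly review what is known. The parabolic version of the model was introduced by Hairer and Shen \cite{HS}. For parabolic equations one can use the strong Feller property \cite{HM} or logarithmic Sobolev inequalities \cite{BB}. The study of the hyperbolic model was started by Oh, Robert, Sosoe and Wang \cite{ORSW1,ORSW2}, who constructed the dynamics \eqref{SG} and proved invariance of the Gibbs measure for $\beta^2<2\pi$. At $\beta^2=2\pi$ the one derivative gained by the wave propagator ceases to be sufficient. Oh and Zine \cite{OZ} found an additional dispersive smoothing effect and extended these results to a slightly larger range, which ends below $2.1\pi$.

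Ergodicity is known for several related equations. Tolomeo \cite{T1} proved unique ergodicity for white-forced hyperbolic equations with function-valued solutions, and Forlano and Tolomeo \cite{FT} treated a two-dimensional cubic equation with noise slightly smoother than white. Seong \cite{Se} proved exponential ergodicity of the sine-Gordon equation on the circle, where no renormalization is needed. In the singular case, Tolomeo \cite{T2} proved ergodicity and conditional uniqueness of the Gibbs measure for polynomial nonlinearities on $\T^2$, without a rate.

Theorem~\ref{T:SG} gives a rate for a singular equation, in a range of $\beta$ that contains those of \cite{ORSW2} and \cite{OZ}. It applies to almost every initial condition, to all its sufficiently regular perturbations, and to deterministic regular data. The upper bound on $\beta$ is technical. We do not cover the whole range $\beta^2<4\pi$ in which the Gibbs measure has a density with respect to the free field, and our constants are not uniform in the size of the torus.

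\medskip
The proof uses a \emph{generalized coupling}. One adds a control to the second of two solutions in order to bring them together, and then uses the Girsanov theorem to estimate the resulting error in law. This technique goes back to \cite{H02,M02,HMS}. We need three specific tools from the literature. The first is the control which cancels the low frequencies of the difference of the nonlinear terms, as in \cite{FT,T2}. The second is the method of Butkovsky, Kulik and Scheutzow \cite{BKS} for turning a controlled pair into a contracting true coupling when the cost of the control has only a small fractional moment. The third is the weighted distance from the weak Harris theorem \cite{HMS}.

To get a rate, one has to repeat the coupling attempt after each failure. For \eqref{SG} this is a problem: after a failure the two solutions have received different white noises, and their difference is as rough as the solutions themselves. We avoid it by writing $\xi$ as the sum of two independent noises, one rough and one smooth. The rough noise carries the whole renormalization and is shared by both solutions, so it acts as a random environment. Only the smooth noise is controlled and resampled.

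To pass the threshold $2\pi$ we use the smoothing effect of \cite{OZ} in a different form. We regard multiplication by the renormalized exponential, followed by the wave propagator, as a random operator, and estimate its Hilbert--Schmidt norm on slowly varying functions. Bounds of this kind are familiar from \cite{Bo,GKO}. Here a second moment computation suffices, because the coupling argument needs no higher moments.

Section~2 contains a mixing theorem for wave equations in a random environment. In Section~3 we state the result for \eqref{SG} and verify the assumptions of that theorem. The coupling lemma for Wiener processes is proved in the Appendix.

\section{A general setup for wave equations in a random environment}

We first fix the notation, and then state and prove the mixing theorem.

\subsection{Generalities and notation}

Let $\T^2=(\R/2\pi\Z)^2$, $e_k(x)=(2\pi)^{-1}e^{ik\cdot x}$ and $\omega_k=(3/4+|k|^2)^{1/2}$. We use the norms $\|f\|_{H^\sigma}^2=\sum_k\omega_k^{2\sigma}|\hat f(k)|^2$ and equip $\cH^\sigma=H^\sigma\times H^{\sigma-1}$ with
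$$
|(f,g)|_\sigma^2:=\|f\|_{H^\sigma}^2+\|g+f/2\|_{H^{\sigma-1}}^2 .
$$
The Wasserstein distance associated with $1\wedge|\cdot|_\sigma$ is denoted by $\cW_\sigma$. Put $\cL=\partial_t^2+\partial_t+1-\Delta$, and let $S(t)$ be the solution group of $\cL X=0$. The $k$th Fourier coefficient of $e^{t/2}X$ is a harmonic oscillator of frequency $\omega_k$, so
$$
|S(t)z|_\sigma=e^{-t/2}|z|_\sigma,\qquad t,\sigma\in\R .
$$

Fix $s,\eps\in(0,1)$. A \emph{path} on an interval $J$ is a real-valued $X\in C(J;H^s)\cap C^1(J;H^{s-1})$. We write $\bX=(X,\partial_tX)$, $\|X\|_J=\sup_J|\bX|_s$ and $\|X\|_n=\|X\|_{[n,n+1]}$. For a forcing term $f$ put
$$
\langle f\rangle_J:=\sup_{[\tau,t]\subset J}\Bigl|\int_\tau^tS(t-r)(0,f(r))\,dr\Bigr|_{s+\eps},\qquad
[f]_J:=\langle f\rangle_J+\|f\|_{L^2(J;H^{-1})}.
$$
Interpolation between $\cH^0$ and $\cH^{s+\eps}$ gives
\begin{equation}\label{short}
\Bigl|\int_\tau^tS(t-r)(0,f(r))\,dr\Bigr|_{s}\le|J|^{\eps/(2s+2\eps)}[f]_J,\qquad[\tau,t]\subset J .
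\end{equation}

For $n\in\Z_+$ let $\tn{\cdot}_n$ be a lower semicontinuous $[0,\infty]$-valued seminorm on the complex space $L^2([n,n+1];H^{-1})$. An \emph{environment} is a function $\Xi\in L^2_{loc}(\R_+;H^{-1})$ for which all these seminorms are finite. Let $W$ and $B$ be independent cylindrical Wiener processes on $L^2(\T^2)$, and let $Q=(1-\Delta)^{-1}$. We study mild solutions of
\begin{equation}\label{eq}
\cL X+\cN(\Xi,X)=\sqrt2\,Q\dot B ,
\end{equation}
where the environment $\Xi$ is adapted to $W$. The term $\cN(\Xi,X)(t)$ is a measurable function of $(t,\Xi(t),X(t))$ which is real-linear in $\Xi$. Let $\zeta_n$ be the solution of $\cL\zeta=\sqrt2Q\dot B$ with zero data at time $n$. It is continuous in $\cH^\sigma$ for all $\sigma<2$, and $\E\|\zeta_n\|_n\le C$. Constants denoted by $C$, or implicit in $\lesssim$, may change from line to line.

\subsection{Main results}

The first assumption says that the nonlinearity is sublinear and locally Lipschitz, and that it gains $\eps$ derivatives.

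\begin{AssA}
For all $n\in\Z_+$, all intervals $J\subset[n,n+1]$, all environments $\Xi$ and all paths $X,Y$ on $J$:
\begin{enumerate}
\item $[\cN(\Xi,X)]_J\le C\tn{\Xi}_n(1+\|X\|_J)^{1-\eps}$;
\item $[\cN(\Xi,X)-\cN(\Xi,Y)]_J\le C\tn{\Xi}_n(1+\|X\|_J)\|X-Y\|_J$.
\end{enumerate}
\end{AssA}

The second one provides a reference environment which forgets its past.

\begin{AssB}
There are $c>0$, a $W$-adapted environment $\Xi$, and environments $\Xi^{(n)}$ depending only on the increments of $W$ after time $n$, such that
$$
\E\tn{\Xi}_l\le C,\qquad \E\tn{\Xi-\Xi^{(n)}}_l\le Ce^{-2c(l-n)},\qquad l\ge n\ge0 .
$$
\end{AssB}

For any $W$-adapted environment $\Xi'$ put
$$
U(\Xi'):=1+\sum_{l\ge0}e^{cl}\,\E\tn{\Xi'-\Xi}_l .
$$

\begin{Theorem}\label{T:gen}
Under Assumptions {\rm A} and {\rm B} there exist $C,r>0$ with the following property. For $i=1,2$ let $X_i$ solve \eqref{eq} in a $W$-adapted environment $\Xi_i$ with $\bX_i(0)=h_i\in\cH^s$. Then for all $t\ge0$
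$$
\E\,\cW_s\bigl(\Law(\bX_1(t)\mid W),\Law(\bX_2(t)\mid W)\bigr)\le Ce^{-rt}\sum_{i=1,2}\bigl(U(\Xi_i)+|h_i|_s\bigr).
$$
\end{Theorem}

The proof rests on two pathwise lemmas. Both use only Assumption A and hold for arbitrary environments. We write $K_n=1+\tn{\Xi}_n$.

\begin{Lemma}\label{L:apriori}
For any initial time $n_0\in\Z_+$ and any data in $\cH^s$, equation \eqref{eq} has a unique global solution. With $b_n=K_n^{1/\eps}+\|\zeta_n\|_n$ it satisfies
\begin{equation}\label{apriori}
\|X\|_n\le2|\bX(n)|_s+Cb_n,\qquad|\bX(n+1)|_s\le\tfrac23|\bX(n)|_s+Cb_n,\qquad n\ge n_0 .
\end{equation}
\end{Lemma}

\begin{proof}
By Assumption A and \eqref{short}, the Duhamel map is a contraction of a ball on a short interval. The length of this interval depends only on $K_n$, on $\|\zeta_n\|_n$ and on the size of the data. As long as the solution exists, A.1 and Young's inequality give, for $t\in[n,n+1]$,
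$$
|\bX(t)|_s\le e^{-(t-n)/2}|\bX(n)|_s+\tfrac1{50}\|X\|_{[n,t]}+Cb_n .
$$
Since $e^{-1/2}+2/50<2/3$, this implies \eqref{apriori} and global existence.
\end{proof}

\begin{Lemma}\label{L:control}
Let $X$ solve \eqref{eq} on $[n,\infty)$ in an environment $\Xi'$, and let $h\in\cH^s$. Put
$$
\Delta_l=\tn{\Xi'-\Xi}_l,\qquad A_l=K_l(1+\|X\|_l),\qquad q=1+6/\eps .
$$
There is a control $g$, non-anticipating in $X$ once the environments are given, with the following property. Let $Y$ solve \eqref{eq} in the environment $\Xi$, with $\bY(n)=h$ and with $B+\int g\,dt$ in place of $B$. Then $w=Y-X$ satisfies, for all $l\ge n$,
\begin{gather}
\|w\|_l\le2|\bw(l)|_s+\Delta_l,\qquad|\bw(l+1)|_s\le\tfrac23|\bw(l)|_s+\Delta_l,\label{contr}\\
\int_l^{l+1}\|g\|_{L^2}^2\,dt\le CA_l^{2q}\bigl(|\bw(l)|_s+\Delta_l\bigr)^2.\label{cost}
\end{gather}
On $[l,l+1]$ the control uses the environments only up to time $l+1$.
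\end{Lemma}

\begin{proof}
For $t\in[l,l+1)$ define
$$
j(t)=\lfloor\log_2(1+\|X\|_{[l,t]})\rfloor,\qquad R(t)=\bigl(C_1K_l4^{j(t)}\bigr)^{1/\eps},
$$
where $C_1$ is a large constant. Let $\Pi(t)$ be the orthogonal projection onto the modes with $\omega_k\le R(t)$. We define $w$ by
$$
\cL w+(1-\Pi)f=0,\qquad f:=\cN(\Xi,X+w)-\cN(\Xi',X),\qquad \bw(n)=h-\bX(n).
$$
The sets $J_j=\{t:j(t)=j\}$ divide $[l,l+1)$ into finitely many intervals. On each of them $\Pi$ is constant, so this equation is locally well posed as in Lemma~\ref{L:apriori}.

Write $f=\cN(\Xi,X+w)-\cN(\Xi,X)+\cN(\Xi-\Xi',X)$. Assumption A gives
$$
[f]_{J_j\cap[l,t]}\le C2^{j}K_l\bigl(\|w\|_{[l,t]}+\Delta_l\bigr).
$$
The operator $1-\Pi$ maps $\cH^{s+\eps}$ to $\cH^s$ with norm at most $R^{-\eps}$. Adding the contributions of the intervals $J_j$, we obtain
$$
|\bw(t)|_s\le e^{-(t-l)/2}|\bw(l)|_s+\frac C{C_1}\sum_{j\ge0}2^{-j}\bigl(\|w\|_{[l,t]}+\Delta_l\bigr).
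$$
With $C_1=100C$ this yields \eqref{contr} and the global existence of $w$.

The path $Y=X+w$ satisfies $\cL Y+\cN(\Xi,Y)=\sqrt2Q\dot B+\Pi f$, so we take $g=2^{-1/2}Q^{-1}\Pi f$. On $[l,l+1]$ we have $\|g\|_{L^2}\lesssim R^3\|f\|_{H^{-1}}$, $R\lesssim A_l^{2/\eps}$ and $\|f\|_{L^2H^{-1}}\lesssim A_l(\|w\|_l+\Delta_l)$. This gives \eqref{cost}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gen}]
Fix $t$ and put $n_0=\lfloor t/2\rfloor$. Let $X$ be one of the two solutions, with environment $\Xi'$ and data $h$. We may assume that $U:=U(\Xi')+|h|_s$ is finite. Let $Y$ and $Y^0$ be the solutions in the reference environment $\Xi$ which start at time $n_0$ from $\bX(n_0)$ and from $0$, respectively.

Since $Y^0$ does not depend on the choice of $X$, it suffices to compare $X$ with $Y$ and $Y$ with $Y^0$. In each comparison we may replace the noise of the second solution after time $n_0$ by any Wiener process independent of $W$ and of the past. Indeed, this does not change its conditional law given $W$.

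Put $\delta=\eps/(8q)$. Then
\begin{equation}\label{powers}
A_l^{4q\delta}\le K_l^\eps+(1+\|X\|_l)^\eps,\qquad b_l^\eps\le 1+K_l+\|\zeta_l\|_l .
\end{equation}

\emph{Step 1: change of the environment.} We have $\E\tn{\Xi'}_l\le CU$. Lemma~\ref{L:apriori}, applied to $\Xi'$, and \eqref{powers} give
\begin{equation}\label{mom}
\E\|X\|_l^\eps\le CU,\qquad\E A_l^{4q\delta}\le CU,\qquad l\ge0 .
\end{equation}
Apply Lemma~\ref{L:control} from time $n_0$ with $\bw(n_0)=0$. Since $\E\Delta_l\le Ue^{-cl}$, \eqref{contr} implies $\E(\|w\|_l+\Delta_l)\le CUe^{-c_1l}$ for some $c_1>0$. By \eqref{cost} and the Cauchy--Schwarz and Jensen inequalities, the cost $I=\int\|g\|_{L^2}^2dt$ satisfies
$$
\E I^\delta\le C\sum_{l\ge n_0}U^{1/2}\bigl(Ue^{-c_1l}\bigr)^{2\delta}\le CUe^{-2\delta c_1n_0}.
$$
Now use Lemma~\ref{L:Girsanov}, with all of $W$ included in the initial $\sigma$-field. It provides a Wiener process $\tilde B$ which equals $B+\int g\,dt$ on $[n_0,t]$ outside an event of probability at most $CU^{1/2}e^{-\delta c_1n_0}$. If $Y$ is driven by $\tilde B$, then
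\begin{equation}\label{step1}
\E\bigl(1\wedge|\bX(t)-\bY(t)|_s\bigr)\le CUe^{-\delta c_1n_0}.
\end{equation}

\emph{Step 2: a Lyapunov function.} We will couple $Y$ and $Y^0$ on consecutive blocks $[n,n+T]$, $n\in n_0+T\Z_+$, where $T$ is a large integer. Let $\cF_n$ be the $\sigma$-field generated by $W$ up to time $n$ and by everything constructed up to that time. The later increments of $W$ will be independent of $\cF_n$. Write $\E_n=\E[\,\cdot\mid\cF_n]$ and put
$$
H_n=\sum_{l\ge n}e^{c(l-n)}\E_n\tn{\Xi-\Xi^{(n)}}_l .
$$
By Assumption B, $\E H_n\le C$. The environments $\Xi^{(n)}$ and $\Xi^{(n+T)}$ are jointly independent of $\cF_n$, and $\E\tn{\Xi^{(n)}-\Xi^{(n+T)}}_l\le Ce^{-2c(l-n-T)}$ for $l\ge n+T$. The triangle inequality therefore gives
$$
\E_nK_l\le C+e^{-c(l-n)}H_n\quad(l\ge n),\qquad\E_nH_{n+T}\le C+e^{-cT}H_n .
$$
Define
$$
V_n=1+H_n+|\bY(n)|_s^\eps+|\bY^0(n)|_s^\eps,\qquad D_n=|\bY(n)-\bY^0(n)|_s .
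$$
Note that $D_n^\delta\le2V_n$. Raise \eqref{apriori} to the power $\eps$ and iterate. However the two driving noises are coupled, we get for all large $T$
\begin{equation}\label{Lyap}
\E_nV_{n+T}\le\tfrac12V_n+C_0,\qquad\sup_{l\ge n}\E_n\bigl(K_l+\|Y\|_l^\eps\bigr)\le CV_n ,
\end{equation}
where $C_0\ge1$ and $C$ do not depend on $T$.

\emph{Step 3: the coupling on one block.} Apply Lemma~\ref{L:control} to the solution $Y$, with $\Xi'=\Xi$ and $h=\bY^0(n)$. By \eqref{contr}--\eqref{powers} and \eqref{Lyap}, the cost satisfies $\E_nI^\delta\le CV_nD_n^{2\delta}$, uniformly in $T$.

Use Lemma~\ref{L:Girsanov} with $\cF=\cF_n$ and with the initial $\sigma$-field generated by $\cF_n$ and by $W$ up to time $n+T$. Drive $Y^0$ on the block by the resulting Wiener process. The increments of this process and of $W$ on the block are independent of each other and of $\cF_n$. Hence the concatenation over all blocks is an admissible noise for $Y^0$.

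Outside a failure event we have $D_{n+T}\le(2/3)^TD_n$, and $|\bY-\bY^0|_s\le2D_n$ on the whole block. The conditional probability $f_n$ of failure satisfies
$$
f_n\le C_2V_nD_n^\delta,\qquad\text{and}\qquad f_n\le1-p_0\ \text{ if }V_n\le4C_0,
$$
where $C_2\ge1$ and $p_0\in(0,1)$ do not depend on $T$.

Put $d_n=1\wedge8C_2V_nD_n^\delta$. Then
$$
\E_nd_{n+T}\le f_n+8C_2(2/3)^{\delta T}D_n^\delta\,\E_nV_{n+T}.
$$
In view of \eqref{Lyap}, we can fix $T$ so large that
$$
\E_nd_{n+T}\le d_n/4\ \text{ if }d_n<1,\qquad\E_nd_{n+T}\le1-p_0/2\ \text{ if }V_n\le4C_0 .
$$

\emph{Step 4: iteration.} Following \cite{HMS}, let $\Phi_n=\sqrt{d_n(\Lambda+V_n)}$ with $\Lambda=4C_0/p_0$. By the Cauchy--Schwarz inequality,
$$
(\E_n\Phi_{n+T})^2\le\E_nd_{n+T}\cdot(\Lambda+V_n/2+C_0).
$$
The second factor never exceeds $(1+p_0/4)(\Lambda+V_n)$. There are three cases.
\begin{itemize}
\item If $d_n<1$, the right-hand side is at most $\Phi_n^2/2$.
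\item If $d_n=1$ and $V_n\le4C_0$, it is at most $(1-p_0/2)(1+p_0/4)\Phi_n^2$.
\item If $d_n=1$ and $V_n>4C_0$, it is at most $\Lambda+3V_n/4\le\frac{\Lambda+3C_0}{\Lambda+4C_0}\Phi_n^2$.
\end{itemize}
Thus $\E_n\Phi_{n+T}\le\rho\Phi_n$ with a constant $\rho<1$. By \eqref{mom}, $\E\Phi_{n_0}\le CU$. If $[n,n+T]$ is the block containing $t$, then
$$
\E\bigl(1\wedge|\bY(t)-\bY^0(t)|_s\bigr)\le3\E d_n\le3\E\Phi_n\le CU\rho^{(n-n_0)/T}.
$$
Together with \eqref{step1} this proves the theorem.
\end{proof}

\section{Exponential ergodicity for the sine-Gordon model}

We now give the precise meaning of \eqref{SG}. Let $\chi\colon\R^2\to[0,1]$ be smooth and radial, equal to $1$ on $\{|k|\le1/2\}$ and to $0$ on $\{|k|\ge1\}$. For $N>0$ let $\mathsf S_N$ be the Fourier multiplier with symbol $\chi(k/N)$.

Let $\mu_0$ be the product of the Gaussian measure with covariance $(1-\Delta)^{-1}$ and the white noise measure. It is carried by $\cH^{-\sigma}$ for every $\sigma>0$. Let $Z$ have law $\mu_0$ and be independent of $\xi$. For $\kappa\in\{0,1\}$ let $\Psi^\kappa$ solve $\cL\Psi^\kappa=\sqrt2\xi$ with data $\kappa Z$. Given $h\in\cH^s$, consider
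\begin{equation}\label{SGN}
\cL u_N+\lambda\gamma_N^\kappa(t)\,\mathsf S_N\sin(\beta\,\mathsf S_Nu_N)=\sqrt2\,\xi,\qquad\bu_N(0)=\kappa Z+h,
\end{equation}
where $\gamma_N^\kappa(t)=\exp\bigl(\frac{\beta^2}2\E[\mathsf S_N\Psi^\kappa(t,x)^2]\bigr)$.

The process $\Psi^1$ is stationary, so $\gamma_N^1$ is a constant, and \eqref{SGN} with $\kappa=1$ is the autonomous model of \cite{ORSW2}. The case $\kappa=0$ corresponds to deterministic data with the time-dependent Wick renormalization, as in \cite{ORSW1}. Put $\Theta_N^\kappa=\gamma_N^\kappa\exp(i\beta\,\mathsf S_N\Psi^\kappa)$. We use the following known facts.

\begin{Proposition}[\cite{ORSW2}]\label{P:known}
Let $0<\beta^2<4\pi$.
\begin{itemize}
\item[\rm(i)] For all $\alpha>\beta^2/4\pi$ and $T>0$, the sequence $\Theta_N^1$ converges in $L^2(\Omega;L^2([0,T];W^{-\alpha,\infty}))$ to a limit $\Theta$.
\item[\rm(ii)] The probability measure $\mu_N\propto\exp\bigl(\frac\lambda\beta\gamma_N^1\int\cos(\beta\,\mathsf S_Nu)\,dx\bigr)\mu_0$ is invariant for the autonomous equation in \eqref{SGN}. The densities $d\mu_N/d\mu_0$ converge in $L^2(\mu_0)$.
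\end{itemize}
\end{Proposition}

The limit $\mu$ of the measures $\mu_N$ is the sine-Gordon Gibbs measure.

\begin{Theorem}\label{T:SG}
Let $\lambda\in\R$, $0<\beta^2<4(3-\sqrt6)\pi$, $\max(\frac12,\frac{\beta^2}{4\pi})<s<3-\sqrt6$ and $\sigma>0$. There exist $C,r>0$ such that the following holds.
\begin{itemize}
\item[\rm(i)] For $\kappa\in\{0,1\}$, $h\in\cH^s$ and every $T>0$, the solutions $\bu_N$ converge in probability in $C([0,T];\cH^{-\sigma})$ to a process $\bu^{\kappa,h}$.
\item[\rm(ii)] There are a $\sigma$-compact set $E_0\subset\cH^{-\sigma}$ with $\mu_0(E_0)=1$, a $\mu_0$-integrable function $C_*\colon E_0\to\R_+$, and Borel transition probabilities $P_t(y,\cdot)$, $y\in E:=E_0+\cH^s$, such that $\Law(\bu^{1,h}(t)\mid Z)=P_t(Z+h,\cdot)$ and
$$
\cW_{-\sigma}\bigl(P_t(z+h,\cdot),\mu\bigr)\le\bigl(C_*(z)+C|h|_s\bigr)e^{-rt},\qquad z\in E_0,\ h\in\cH^s,\ t\ge0 .
$$
The Gibbs measure $\mu$ is the only probability measure on $E$ which is invariant under all $P_t$.
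\item[\rm(iii)] For every $h\in\cH^s$ and $t\ge0$,
$$
\cW_{-\sigma}\bigl(\Law(\bu^{0,h}(t)),\mu\bigr)\le C(1+|h|_s)e^{-rt}.
$$
\end{itemize}
\end{Theorem}

\begin{Remark}
The convergence in (iii) does not hold in total variation. The proof shows that $u^{0,h}(t)-\Psi^0(t)\in H^s$. By the law of large numbers, the average of $\omega_k^2|\hat u^{0,h}(t,k)|^2$ over $|k|\le R$ therefore tends to $1-e^{-t}$ as $R\to\infty$. Under $\mu$ the same average tends to $1$. So the two laws are mutually singular for every $t$.
\end{Remark}

Since $s<3-\sqrt6$, we have $2s<1+s^2/3$. For the rest of the section fix $\eps>0$ and $\alpha$ such that
\begin{equation}\label{param}
2s+\eps\le1+\frac{s^2}3,\qquad\max\Bigl(\frac12,\frac{\beta^2}{4\pi}\Bigr)<\alpha<a:=s(1-\eps).
\end{equation}
In particular, $s+\eps<1$.

\subsection{Sine-Gordon model, I: pathwise estimates}

In what follows, $L$ and $M$ range over $\{1,2,4,\dots\}$. Let $\pi_1=\mathsf S_1$ and $\pi_L=\mathsf S_L-\mathsf S_{L/2}$ for $L\ge2$. Given $n$, divide $[n,n+1)$ into $M$ equal intervals $I_1,\dots,I_M$. Let $\mathcal V_{L,M}$ be the set of functions $G(t,x)$ which are constant in $t$ on each $I_j$, have Fourier support in $\{|m|\le M\wedge(L/8)\}$, and satisfy $\sup_t\|G(t)\|_{L^2}\le1$. We define $\tn{\Xi}_n=\sum_Lp_{n,L}(\Xi)$, where
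$$
p_{n,L}(\Xi):=L^{-a}\|\pi_L\Xi\|_{L^2([n,n+1];L^\infty)}+\sum_{M\le L^{1/3}}M^{-s^2}\sup_{G\in\mathcal V_{L,M}}\langle G\,\pi_L\Xi\rangle_{[n,n+1]} .
$$
Bernstein's inequality gives the crude bound
\begin{equation}\label{crude}
p_{n,L}(\Xi)\lesssim L\,\|\pi_L\Xi\|_{L^2([n,n+1]\times\T^2)} .
\end{equation}
Thus every $p_{n,L}$ is a continuous seminorm on $L^2([n,n+1];H^{-1})$.

\begin{Lemma}\label{L:A}
Let $\varrho\colon\R_+\to\R$ be bounded and Lipschitz. Then $\cN(\Xi,X)=\lambda\varrho(t)\im(\Xi e^{i\beta X})$ satisfies Assumption {\rm A}.
\end{Lemma}

\begin{proof}
Define $p\in(1,2)$ by $1/p=1-(s+\eps)/2$. By Sobolev embedding, $L^p\subset H^{s+\eps-1}$ and $H^s\subset L^{2/(1-s)}$. For a function $F$ on $J\times\T^2$ let $\|F\|_*$ be the smallest constant such that $\|F(t)\|_{L^2}\le\|F\|_*$ and
\begin{align*}
\|F(t,\cdot+y)-F(t',\cdot)\|_{L^2}&\le\|F\|_*(|y|+|t-t'|)^{s^2},\\
\|F(t,\cdot+y)-F(t,\cdot)\|_{L^p}&\le\|F\|_*|y|^{a}
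\end{align*}
for all $t,t'\in J$ and $y\in\T^2$. Multiplication by $\varrho$ is bounded in this norm. The lemma therefore follows from the estimates
\begin{gather}
[\Xi F]_J\lesssim\tn{\Xi}_n\|F\|_*,\label{lin}\\
\|e^{i\beta X}\|_*\lesssim(1+\|X\|_J)^{1-\eps},\qquad\|e^{i\beta X}-e^{i\beta Y}\|_*\lesssim(1+\|X\|_J)\|X-Y\|_J ,\label{nonlin}
\end{gather}
where the product is defined as $\Xi F=\sum_LF\,\pi_L\Xi$.

\emph{Proof of \eqref{lin}.} Extend $F$ to $[n,n+1]$ by its values at the endpoints of $J$, and assume that $\|F\|_*=1$. We show that $[F\,\pi_L\Xi]_{[n,n+1]}\lesssim p_{n,L}(\Xi)$ for each $L$.

Put $G=\mathsf S_{L/8}F$. Then $\|F-G\|_{L^p}\lesssim L^{-a}$, so at each time
$$
\|(F-G)\pi_L\Xi\|_{H^{s+\eps-1}}\lesssim L^{-a}\|\pi_L\Xi\|_{L^\infty}.
$$
This bounds the contribution of $F-G$.

The product of $\pi_L\Xi$ with any function having Fourier support in $\{|m|\le L/8\}$ contains only modes with $\omega_k\asymp L$. In particular $\|G\,\pi_L\Xi\|_{H^{-1}}\lesssim L^{-1}\|\pi_L\Xi\|_{L^\infty}$, and it remains to estimate $\langle G\,\pi_L\Xi\rangle$.

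Let $G_M$ be equal on each $I_j$ to the value of $\mathsf S_MG$ at the left endpoint of $I_j$, and let $G_{1/2}=0$. Then $\sup_t\|G-G_M\|_{L^2}\lesssim M^{-s^2}$, and hence $G_M-G_{M/2}\in CM^{-s^2}\mathcal V_{L,M}$. If $M_*$ is the largest $M\le L^{1/3}$, then
$$
G=\sum_{M\le M_*}(G_M-G_{M/2})+(G-G_{M_*}).
$$
The sum is controlled by the second term of $p_{n,L}$. For the remainder,
$$
\|(G-G_{M_*})\pi_L\Xi\|_{H^{s+\eps-1}}\lesssim L^{s+\eps-1-s^2/3}\|\pi_L\Xi\|_{L^\infty}\le L^{-a}\|\pi_L\Xi\|_{L^\infty}
$$
by \eqref{param}. This proves \eqref{lin}.

\emph{Proof of \eqref{nonlin}.} Write $\nabla\!_*F=F(t,\cdot+y)-F(t',\cdot)$ and $\ell=|y|+|t-t'|$. For every path we have $\|\nabla\!_*X\|_{L^2}\lesssim\|X\|_J\ell^s$; for the time increment, interpolate between $H^s$ and $H^{s-1}$. Therefore
$$
\|\nabla\!_*e^{i\beta X}\|_{L^2}\lesssim1\wedge\|X\|_J\ell^s\le(\|X\|_J\ell^s)^\theta,\qquad\theta\in[0,1].
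$$
Taking $\theta=s$ and $\theta=1-\eps$ gives the first bound.

For the second bound let $w=Y-X$ and $F=e^{i\beta X}(e^{i\beta w}-1)$. Pointwise, $|F|\lesssim|w|$ and
$$
|\nabla\!_*F|\lesssim|\nabla\!_*w|+(1\wedge|\nabla\!_*X|)\,|w(t')| .
$$
We also have $\|1\wedge|\nabla\!_*X|\|_{L^{2/\theta}}\le\|\nabla\!_*X\|_{L^2}^\theta$ and $\|w(t')\|_{L^{2/(1-s)}}\lesssim\|w\|_J$. H\"older's inequality with $\theta=s$ gives the required $L^2$ estimate, and with $\theta=1-\eps$ it gives the $L^p$ estimate.
\end{proof}

\subsection{Sine-Gordon model, II: bounds on the environment}

Let $\Theta^{(n)}$ be the conditional expectation of $\Theta$ given the restriction of $\xi$ to times after $n$. Put $\Theta^1=\Theta$ and $\Theta^0=\Theta^{(0)}$. We repeatedly use the following elementary fact. The conditional expectation of the Wick exponential of a Gaussian variable, given a jointly Gaussian family, is the Wick exponential of the conditional expectation. For example, $\Theta_N^0=\E[\Theta_N^1\mid\xi]$.

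\begin{Lemma}\label{L:B}
There are $C,c>0$ such that for all $l\ge n\ge0$ and $\kappa\in\{0,1\}$
$$
\E\tn{\Theta}_l\le C,\qquad\E\tn{\Theta-\Theta^{(n)}}_l\le Ce^{-2c(l-n)},\qquad\lim_{N\to\infty}\E\tn{\Theta_N^\kappa-\Theta^\kappa}_l=0 .
$$
\end{Lemma}

\begin{proof}
\emph{Step 1: the covariance.} Let $\Gamma(t,x)$ be the space-time covariance of $\Psi^1$. It is even in $t$. For $t>0$ it solves $\cL\Gamma=0$ with data $(\Gamma_0,0)$, where $\Gamma_0(x)=-\frac1{2\pi}\log|x|+O(1)$ is the Green function of $1-\Delta$. Hence $-\partial_t\Gamma$ is the fundamental solution of $\cL$. For $0<t\le1$ this means
$$
-\partial_t\Gamma(t,x)=\frac{e^{-t/2}\cos\bigl(\frac{\sqrt3}2\sqrt{t^2-|x|^2}\bigr)}{2\pi\sqrt{t^2-|x|^2}}\,1_{\{|x|<t\}} .
$$
The numerator is $1+O(t)$. Integration in time gives
\begin{equation}\label{Gamma}
\Gamma(t,x)=-\tfrac1{2\pi}\log(|t|+|x|)+O(1),\qquad|t|\le1 .
\end{equation}
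Moreover $|\hat\Gamma(t,k)|\le\hat\Gamma_0(k)\lesssim\omega_k^{-2}$, so $\Gamma(t)$ is bounded in $H^{1-\eta}$ for each $\eta\in(0,1)$.

We claim that
\begin{equation}\label{rho}
\rho_k(t):=\E\bigl[\hat\Theta(r+t,k)\overline{\hat\Theta(r,k)}\bigr]=\int_{\T^2}e^{\beta^2\Gamma(t,x)}e^{-ik\cdot x}\,dx .
\end{equation}
For $\Theta_N^1$ this holds with $\mathsf S_N^2\Gamma$ in place of $\Gamma$. Expand the exponential into convolution powers of the Fourier coefficients. The resulting series is dominated by the one for $e^{\beta^2\Gamma_0}\in L^1$, so we can let $N\to\infty$.

\emph{Step 2: decorrelation in time.} Let $\Sigma_L(t)$ be the sum of $|\rho_k(t)|$ over the support of $\pi_L$. Since $|\rho_k(t)|\le\rho_k(0)$, Proposition~\ref{P:known}(i) gives $\Sigma_L(t)\lesssim L^{2\alpha}$.

On the other hand, $\sup_xe^{\beta^2\Gamma(t,x)}\lesssim|t|^{-2\alpha}$ by \eqref{Gamma}. The description of $H^{1-\eta}$ by differences then gives $\|e^{\beta^2\Gamma(t)}\|_{H^{1-\eta}}\lesssim|t|^{-2\alpha}$. By the Cauchy--Schwarz inequality, $\Sigma_L(t)\lesssim L^\eta|t|^{-2\alpha}$. We use the first bound for $|t|\le1/L$ and the second one otherwise. As $\alpha>1/2$,
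\begin{equation}\label{gain}
\int_{-1}^1\Sigma_L(t)\,dt\lesssim L^{2\alpha-1+\eta}.
\end{equation}

\emph{Step 3: the operator bound.} By stationarity we may take $l=0$. For an interval $I\subset[0,1]$ and $|m|\le L/8$ put
$$
z_m(I)=\int_IS(-r)\bigl(0,e_m\pi_L\Theta(r)\bigr)\,dr .
$$
The explicit form of $S$ gives
$$
|z_m(I)|_{s+\eps}^2=\frac1{8\pi^2}\sum_{\pm}\sum_k\omega_{k+m}^{2(s+\eps-1)}\Bigl|\int_Ie^{r/2\pm i\omega_{k+m}r}\,\widehat{\pi_L\Theta}(r,k)\,dr\Bigr|^2 .
$$
Here $\omega_{k+m}\asymp L$. Writing $\nu=2(s+\eps+\alpha)-3$, we get from \eqref{gain}
$$
\E|z_m(I)|_{s+\eps}^2\lesssim|I|L^{\nu+\eta}.
$$

Every interval $I\subset I_j$ is a disjoint union of at most two dyadic intervals of each length between $1/L$ and $1/M$, and at most two intervals $I'$ shorter than $1/L$. For the latter,
$$
|z_m(I')|_{s+\eps}^2\lesssim L^{2(s+\eps)-3}\|\pi_L\Theta\|_{L^2(I_j\times\T^2)}^2 .
$$
At each dyadic length we bound the largest square by the sum of all squares. This gives
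$$
\sum_{j=1}^M\E\sup_{I\subset I_j}|z_m(I)|_{s+\eps}^2\lesssim\log^2(2L)\,L^{\nu+\eta}\lesssim L^{\nu+2\eta}.
$$

A function $G\in\mathcal V_{L,M}$ has the form $\sum_{j,m}g_{j,m}1_{I_j}e_m$ with $\sum|g_{j,m}|^2\le M$, and $m$ takes $O(M^2)$ values. By the Cauchy--Schwarz inequality,
$$
\E\sup_{G\in\mathcal V_{L,M}}\langle G\,\pi_L\Theta\rangle_{[0,1]}^2\le M\sum_{j,m}\E\sup_{I\subset I_j}|z_m(I)|_{s+\eps}^2\lesssim M^3L^{\nu+2\eta}.
$$
We sum over $M\le L^{1/3}$ and use Proposition~\ref{P:known}(i) for the first term of $p_{l,L}$. By \eqref{param},
\begin{equation}\label{pbound}
\E\,p_{l,L}(\Theta)\lesssim L^{\alpha-a}+L^{s+\eps+\alpha-1-s^2/3+\eta}\le L^{\alpha-a}+L^{\alpha-s+\eta}\lesssim L^{-\eta},
\end{equation}
where we have chosen $\eta=(a-\alpha)/2$. This proves the first claim.

\emph{Step 4: loss of memory.} For $t\ge n$, the field $\Theta^{(n)}(t)$ is the Wick exponential of the stochastic convolution started at time $n$. Let $\Gamma'$ be the spatial covariance of this convolution. Then $\Gamma_0-\Gamma'$ is the covariance of the first component of $S(t-n)Z$. Hence
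$$
(1-\vartheta)\hat\Gamma_0\le\hat\Gamma'\le\hat\Gamma_0,\qquad\vartheta:=1\wedge Ce^{-(t-n)}.
$$
Expand as in the proof of \eqref{rho}, and use $1-(1-\vartheta)^j\le j\vartheta$ in the term of order $j$. We obtain
$$
\E|\hat\Theta(t,k)-\hat\Theta^{(n)}(t,k)|^2=\E|\hat\Theta(t,k)|^2-\E|\hat\Theta^{(n)}(t,k)|^2\le\vartheta\,\|\beta^2\Gamma_0e^{\beta^2\Gamma_0}\|_{L^1}.
$$
By Jensen's inequality, \eqref{pbound} also holds for $\Theta^{(n)}$. Together with \eqref{crude} this yields
$$
\E\tn{\Theta-\Theta^{(n)}}_l\lesssim\sum_L\min\bigl(L^{-\eta},L^2e^{-(l-n)/2}\bigr),
$$
and the second claim follows.

\emph{Step 5: convergence.} Let $\Psi'$ be an independent copy of $\Psi^1$. The field $\mathsf S_N\Psi^1+(1-\mathsf S_N^2)^{1/2}\Psi'$ has the law of $\Psi^1$, and the conditional expectation of its Wick exponential given $\Psi^1$ is $\Theta_N^1$. By Jensen's inequality, \eqref{pbound} therefore holds for $\Theta_N^1$ and $\Theta_N^0$, uniformly in $N$. For fixed $L$ we have $\E\,p_{l,L}(\Theta_N^\kappa-\Theta^\kappa)\to0$ by \eqref{crude} and Proposition~\ref{P:known}(i). Dominated convergence gives the last claim.
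\end{proof}

\subsection{Sine-Gordon model, III: exponential ergodicity}

\begin{proof}[Proof of Theorem~\ref{T:SG}]
\emph{Step 1: the limit equation.} Write $\cN_0(\Xi,v)=\lambda\im(\Xi e^{i\beta v})$. By Lemmas~\ref{L:A} and \ref{L:B}, and by Lemma~\ref{L:apriori} with zero noise, the problem
$$
\cL v+\cN_0(\Theta^\kappa,v)=0,\qquad\bv(0)=h
$$
has a unique global solution. The function $v_N=u_N-\Psi^\kappa$ satisfies
\begin{align*}
\cL(v-v_N)={}&\mathsf S_N\bigl(\cN_0(\Theta_N^\kappa,\mathsf S_Nv_N)-\cN_0(\Theta_N^\kappa,v)\bigr)\\
&+\mathsf S_N\cN_0(\Theta_N^\kappa-\Theta^\kappa,v)-(1-\mathsf S_N)\cN_0(\Theta^\kappa,v).
\end{align*}

Suppose that $\tn{\Theta_N^\kappa-\Theta^\kappa}_n\to0$ for all $n$ along some sequence. The Duhamel integrals of the last two terms then tend to zero in $\cH^s$, by A.1 and the gain of $\eps$ derivatives. By A.2, the $[\,\cdot\,]_J$-norm of the first term is at most
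$$
C\tn{\Theta_N^\kappa}_n(1+\|v\|_J)\bigl(\|v_N-v\|_J+\|(1-\mathsf S_N)v\|_J\bigr).
$$
Applying \eqref{short} on consecutive short intervals, we get $\|v_N-v\|_{[0,T]}\to0$ for all $T$ and all $h$. In view of Lemma~\ref{L:B}, this proves (i) with $u^{\kappa,h}=\Psi^\kappa+v$.

\emph{Step 2: splitting the noise.} We realize the white noise as
$$
\xi=(1-Q^2)^{1/2}\dot W+Q\dot B,
$$
with $Z,W,B$ independent. Then $\Psi^0=\psi+\zeta_0$, where $\psi$ is adapted to $W$. The function $\varrho(t)=\exp(\frac{\beta^2}2\E\,\zeta_0(t,x)^2)$ is bounded and Lipschitz. Define
$$
\Xi^Z=\E[\Theta\mid Z,W],\qquad\Xi=\E[\Theta\mid W],\qquad\Xi^{(n)}=\E[\Theta^{(n)}\mid W].
$$
These are the Wick exponentials of the corresponding parts of $\Psi^1$. In particular, $\Xi^Z$ is adapted to $(Z,W)$, $\Xi$ is adapted to $W$, and $\Xi^{(n)}$ depends only on the increments of $W$ after time $n$. We have
\begin{equation}\label{factor}
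\Theta^1=\varrho\,\Xi^Ze^{i\beta\zeta_0},\qquad\Theta^0=\varrho\,\Xi\,e^{i\beta\zeta_0}.
\end{equation}
Indeed, the analogous identities hold for each $N$. They pass to the limit because $\mathsf S_N\zeta_0\to\zeta_0$ in $C([0,T];C^{3/4})$ and $\alpha<3/4$.

Consequently $X=\zeta_0+v$ solves \eqref{eq} with the nonlinearity of Lemma~\ref{L:A} and with $\bX(0)=h$. The environment is $\Xi^Z$ if $\kappa=1$ and $\Xi$ if $\kappa=0$. Moreover,
\begin{equation}\label{decomp}
\bu^{\kappa,h}(t)=\kappa S(t)Z+(\psi,\partial_t\psi)(t)+\bX(t).
\end{equation}

\emph{Step 3: the assumptions of Theorem~\ref{T:gen}.} Assumption A holds by Lemma~\ref{L:A}. Since $\Xi-\Xi^{(n)}=\E[\Theta-\Theta^{(n)}\mid W]$, Assumption B follows from Lemma~\ref{L:B} and Jensen's inequality. Similarly, $\Xi^Z-\Xi=\E[\Theta-\Theta^{(0)}\mid Z,W]$, and therefore
$$
\int U(\Xi^z)\,\mu_0(dz)\le1+C\sum_le^{-cl}<\infty .
$$

Choose a sequence $N_j$ along which $\tn{\Theta_N^1-\Theta}_n\to0$ almost surely for all $n$. By Fubini's theorem and inner regularity, there is a $\sigma$-compact set $E_0$ of full $\mu_0$-measure with the following property. For $z\in E_0$ we have $U(\Xi^z)<\infty$, and both this convergence and \eqref{factor} hold almost surely given $Z=z$. The set $E=E_0+\cH^s$ is also $\sigma$-compact in $\cH^{-\sigma}$.

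By Step 1, for $y=z+h\in E$ the solutions of the autonomous equation in \eqref{SGN} started from $y$ converge almost surely along $N_j$. Let $P_t(y,\cdot)$ be the law of the limit at time $t$. It depends only on $y$, and it is Borel as a pointwise limit of Borel kernels. For bounded continuous $\phi$, Proposition~\ref{P:known}(ii) with $\kappa=1$ and $h=0$ gives
$$
\int\phi\,d\mu=\lim_N\E\Bigl[\frac{d\mu_N}{d\mu_0}(Z)\,\phi(\bu_N(t))\Bigr]=\int P_t\phi\,d\mu .
$$
Thus $\mu$ is invariant.

\emph{Step 4: conclusion.} Let $\nu_t=\Law(\bu^{0,0}(t))$. The term $\psi$ in \eqref{decomp} is a function of $W$ and is the same for all solutions. Hence Theorem~\ref{T:gen} gives, for some $r\in(0,1/2]$,
\begin{align*}
\cW_{-\sigma}\bigl(P_t(z+h,\cdot),\nu_t\bigr)&\le C\bigl(U(\Xi^z)+|z|_{-\sigma}+|h|_s\bigr)e^{-rt},\\
\cW_{-\sigma}\bigl(\Law(\bu^{0,h}(t)),\nu_t\bigr)&\le C(1+|h|_s)e^{-rt}.
\end{align*}
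We now use the invariance of $\mu$, the bound $\cW_{-\sigma}\le1$ and the Cauchy--Schwarz inequality:
$$
\cW_{-\sigma}(\mu,\nu_t)\le\Bigl\|\frac{d\mu}{d\mu_0}\Bigr\|_{L^2(\mu_0)}\Bigl(\int\cW_{-\sigma}(P_t(z,\cdot),\nu_t)\,\mu_0(dz)\Bigr)^{1/2}\le Ce^{-rt/2}.
$$
The bounds in (ii) and (iii) follow, with $r/2$ in place of $r$.

Finally, let $\mu'$ be an invariant probability measure on $E$. For bounded Lipschitz $\phi$, dominated convergence gives $\int\phi\,d\mu'=\int P_t\phi\,d\mu'\to\int\phi\,d\mu$. Hence $\mu'=\mu$.
\end{proof}

\appendix
\section*{Appendix. Coupling a shifted Wiener process with a Wiener process}
\setcounter{section}{1}
\setcounter{Theorem}{0}

For a finite-dimensional Brownian motion, total variation bounds of the following type are proved in the Appendix of \cite{BKS}. We need a conditional version for cylindrical processes, so we include a proof.

\begin{Lemma}\label{L:Girsanov}
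For $\delta\in(0,1/2]$ there is a positive non-increasing function $\mathsf p$ on $\R_+$ with the following property. Let $B$ be a cylindrical Wiener process with respect to a filtration $(\cG_t)_{t\in[t_0,t_1]}$, and let $\cF\subset\cG_{t_0}$. Let $g$ be progressively measurable, put $I=\int_{t_0}^{t_1}\|g\|^2dt$, and suppose that $\E[I^\delta\mid\cF]\le m$ for a finite $\cF$-measurable $m$. Then, on an extension of the probability space, there is a cylindrical Wiener process $\tilde B$ whose increments are independent of $\cG_{t_0}$ and such that
$$
\P\Bigl(\tilde B\ne B+\int_{t_0}^\cdot g\,dt\Bigm|\cF\Bigr)\le\min\bigl(6\sqrt m,\,1-\mathsf p(m)\bigr).
$$
\end{Lemma}

\begin{proof}
We may assume that $B(t_0)=0$ and $m>0$. Let $\ell>0$ be $\cF$-measurable. Let $g^\ell$ be the process $g$ switched off once $\int\|g\|^2dt$ reaches $\ell$, and put
$$
\mathcal E=\exp\Bigl(-\int\langle g^\ell,dB\rangle-\frac12\int\|g^\ell\|^2dt\Bigr),\qquad\varpi=(1\wedge\mathcal E)\,1_{\{I\le\ell\}} .
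$$
By the Girsanov theorem, for every measurable set $A$ of trajectories,
$$
\P(B\in A)=\E\Bigl[\mathcal E\,1_A\Bigl(B+\int g^\ell\Bigr)\Bigm|\cG_{t_0}\Bigr]\ge\E\Bigl[\varpi\,1_A\Bigl(B+\int g\Bigr)\Bigm|\cG_{t_0}\Bigr].
$$
Set $\tilde B=B+\int g$ with probability $\varpi$. Otherwise draw $\tilde B$ from the normalized difference of the measures on the left and on the right. Then $\tilde B$ has the Wiener law conditionally on $\cG_{t_0}$, and the conditional probability of failure is at most $1-\E[\varpi\mid\cF]$. Note that
$$
\P(I>\ell\mid\cF)\le m\ell^{-\delta},\qquad\E\bigl[|\log\mathcal E|\bigm|\cF\bigr]\le\sqrt\ell+\ell/2 .
$$

If $m\le1/36$, take $\ell=m^{1/(2\delta)}\le m$. Since $1-1\wedge\mathcal E\le|\log\mathcal E|$, the probability of failure is at most $3\sqrt m\le1/2$.

If $m>1/36$, take $\ell=\ell_m:=(4m)^{1/\delta}$. With conditional probability at least $1/2$ we have both $I\le\ell$ and $|\log\mathcal E|\le4\sqrt\ell+2\ell$. In both cases the claim holds with $\mathsf p(m)=\frac12\exp(-4\sqrt{\ell_m}-2\ell_m)$.
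\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BB} R. Bauerschmidt, T. Bodineau. Log-Sobolev inequality for the continuum sine-Gordon model. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{Bo} J. Bourgain. Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.} 176 (1996).

\bibitem{BKS} O. Butkovsky, A. Kulik, M. Scheutzow. Generalized couplings and ergodic rates for SPDEs and other Markov models. \emph{Ann. Appl. Probab.} 30 (2020).

\bibitem{FT} J. Forlano, L. Tolomeo. On the unique ergodicity for a class of 2 dimensional stochastic wave equations. \emph{Trans. Amer. Math. Soc.} 377 (2024).

\bibitem{GKO} M. Gubinelli, H. Koch, T. Oh. Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity. \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{H02} M. Hairer. Exponential mixing properties of stochastic PDEs through asymptotic coupling. \emph{Probab. Theory Related Fields} 124 (2002).

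\bibitem{HM} M. Hairer, J. C. Mattingly. The strong Feller property for singular stochastic PDEs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).

\bibitem{HMS} M. Hairer, J. C. Mattingly, M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. \emph{Probab. Theory Related Fields} 149 (2011).

\bibitem{HS} M. Hairer, H. Shen. The dynamical sine-Gordon model. \emph{Comm. Math. Phys.} 341 (2016).

\bibitem{M02} J. C. Mattingly. Exponential convergence for the stochastically forced Navier--Stokes equations and other partially dissipative dynamics. \emph{Comm. Math. Phys.} 230 (2002).

\bibitem{ORSW1} T. Oh, T. Robert, P. Sosoe, Y. Wang. On the two-dimensional hyperbolic stochastic sine-Gordon equation. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 9 (2021).

\bibitem{ORSW2} T. Oh, T. Robert, P. Sosoe, Y. Wang. Invariant Gibbs dynamics for the dynamical sine-Gordon model. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 151 (2021).

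\bibitem{OZ} T. Oh, Y. Zine. Hyperbolic sine-Gordon model beyond the first threshold. Preprint (2025).

\bibitem{Se} K. Seong. Exponential ergodicity for the stochastic hyperbolic sine-Gordon equation on the circle. \emph{J. Stat. Phys.} 191 (2024).

\bibitem{T1} L. Tolomeo. Unique ergodicity for a class of stochastic hyperbolic equations with additive space-time white noise. \emph{Comm. Math. Phys.} 377 (2020).

\bibitem{T2} L. Tolomeo. Ergodicity for the hyperbolic $P(\Phi)_2$-model. Preprint (2023).

\end{thebibliography}

\end{document}
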